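\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Infinitely many sinks at zero entropy]{Renormalization in the cubic H\'enon family:\\ infinitely many sinks at zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider strongly dissipative cubic H\'enon maps
$$
F_{a,v,b}:(x,y)\mapsto (x^3-ax+v-by,\,x).
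$$
We prove that for almost every small Jacobian $b$, and for a residual set of Jacobians, one of these maps has zero topological entropy and infinitely many sinks. Thus a polynomial automorphism can have infinitely many attractors without having a horseshoe. The number of sinks is also unbounded in the interior of the zero entropy region. The proof uses the quartic fixed point of period doubling renormalization. Near this point a non-zero Jacobian splits two critical points into three. One of the three is spent on a sink, and the other two repeat the process.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Strongly dissipative maps of the plane are expected to pass to chaos in the way interval maps do. For perturbations of unimodal maps this was established in \cite{CEK}, \cite{GST} and \cite{CLM}. Lyubich and Martens \cite{LM} then found that the topology of such maps is far from one-dimensional: the heteroclinic web bifurcates infinitely often inside the zero entropy region. Those bifurcations concern wandering orbits only. The recurrent dynamics remains that of an interval map, with a single attractor. Later, Crovisier, Pujals and Tresser \cite{CPT} extended the period doubling picture to all mildly dissipative maps with zero entropy. Crovisier, Lyubich, Pujals and Yang \cite{CLPY} proved that renormalizations become one-dimensional when there is a single regular critical point.

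In one dimension the number of attractors of a polynomial is bounded by the number of its critical points. In the plane this bound is destroyed by the Newhouse phenomenon \cite{N}, but that mechanism needs horseshoes. One may hope that finiteness returns when the entropy vanishes. Finiteness questions of this kind are raised in \cite[\S1]{CPT}, and Problem IV of \cite{LM} asks about the zero entropy region of analytic families other than the quadratic one.

We show that finiteness fails already in degree three, and arbitrarily close to dimension one. \emph{For Lebesgue almost every small $b$ there is a map $F_{a,v,b}$ with zero topological entropy and infinitely many sinks} (Theorem \ref{main}). Its periodic orbits are all hyperbolic, and their periods are powers of two. By contrast, a cubic polynomial has at most two sinks, and a strongly dissipative quadratic H\'enon map with zero entropy has at most one. We also find open sets of cubic H\'enon maps with zero entropy, finitely many periodic orbits and as many sinks as we like (Corollary \ref{open}).

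The mechanism is the following. On the boundary of chaos of bimodal maps there are \emph{tricritical} maps, for which one critical point is mapped to the other (\S\ref{tri}). Their renormalizations converge to a fixed point $g_*$ with a quartic critical point. This fixed point has three unstable directions. A composition of two folds of the interval excites only two of them. In the plane the Jacobian of the transition between the folds excites the third (\S\ref{thin}). However small that Jacobian is, renormalization amplifies it until the quartic point has split into three independent quadratic ones. The Jacobian determines where the orbit of renormalizations leaves $g_*$. For suitable Jacobians it leaves near a map in which one critical point is attracted to a sink while the other two are again tricritical (\S\ref{unst}). We are then back where we started, with one more sink (\S\ref{split}). No entropy is created on the way (\S\ref{sinks}).

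\begin{rem}
The quartic fixed point was found numerically by Chang, Wortis and Wright \cite{CWW}. The observation that two-dimensional maps excite its third unstable direction is due to Kuznetsov \cite{K}, on numerical and heuristic grounds. What is new here is the return from the split state to a tricritical one, and the infinite repetition of this cycle. The coordinates of \S\ref{thin} adapt those of \cite{CLM}. The transversality argument of \S\ref{tri} follows the method of horizontal vector fields in \cite{L}.
\end{rem}

\begin{rem}
We produce infinitely many sinks, not infinitely many Cantor attractors. We do not decide whether Morse-Smale maps are dense in the whole zero entropy region, which is Problem IV(2) of \cite{LM}.
\end{rem}

\section{Preliminaries}\label{prelim}

The entropy of a H\'enon map is that of its restriction to the compact set of points with bounded orbit. A \emph{sink} is a hyperbolic attracting periodic orbit. A \emph{Feigenbaum map} is an analytic unimodal map which is infinitely renormalizable of period doubling type. It is \emph{quartic} if its critical point has order four.

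We use the renormalization theory of Sullivan, McMullen and Lyubich \cite{Su}, \cite{McM2}, \cite{L}. It holds for every even order of the critical point, see \cite[\S1.5]{L} and \cite{GY}. There is a quartic Feigenbaum map $g_*$, a function of $x^4$, with
$$
g_*(0)=1,\qquad g_*(x)=\lambda^{-1}g_*^2(\lambda x),\qquad \lambda=g_*(1)\in(-1,0).
$$
It has a polynomial-like extension of degree four. Fix a domain $\Omega$ of such an extension, slightly smaller than a given one. The diameters of the sets $g_*^j(\lambda^k\Omega)$, $0\le j\le 2^k$, tend to zero uniformly as $k\to\infty$. Fix also an interval $I\subset\Omega$, slightly larger than $[-1,1]$, with $g_*(I)\subset\inter I$. Take a large odd integer $N$ and put
$$
p=2^N,\qquad \sigma=\lambda^N\in(-\tfrac12,0).
$$

Let $\BB$ be the space of bounded holomorphic functions on $\Omega$ normalized by $g(0)=1$ and $g'''(0)=0$. For $g\in\BB$ near $g_*$ let $Rg=A^{-1}\circ g^p\circ A$. Here $A$ is the affine map near $x\mapsto\sigma x$ that restores the normalization. The operator $R$ is holomorphic and compact. The results just cited give the following.

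\begin{enumerate}
\item[(R1)] The normalized renormalizations of a quartic Feigenbaum map are eventually defined on $\Omega$ and converge to $g_*$. Near $g_*$, the real maps whose $R$-orbit stays near $g_*$ and converges to it are exactly the quartic Feigenbaum maps.
\item[(R2)] On functions of $x^4$, the fixed point $g_*$ is hyperbolic with one unstable direction. The unstable curve contains real maps, arbitrarily near $g_*$, with a superattracting cycle of period a power of two.
\end{enumerate}
We also need three facts about real polynomials.
\begin{enumerate}
\item[(P1)] Quartic polynomials form a full family \cite[\S II.4]{dMvS}. A piecewise monotone map with three turning points, and without attracting cycles or wandering intervals, is combinatorially equivalent to a quartic polynomial.
\item[(P2)] Two real quartic polynomials with real simple critical points and only repelling cycles are affinely conjugate if they are combinatorially equivalent on the real line \cite{KSS}, \cite{Sh}.
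\item[(P3)] The quartic Feigenbaum polynomial $q_*(x)=t_*-x^4$ has no invariant line field on its Julia set \cite{Sh}.
\end{enumerate}

Write $\beta(g)=g'(0)$ and $\alpha(g)=g''(0)$.

\begin{lem}\label{hyp}
The point $g_*$ is a hyperbolic fixed point of $R$ in $\BB$ with three unstable directions. There are holomorphic functions $\omega,\omega_1,\omega_2$ with $\omega(g_*)=\sigma^{-3}$, $\omega_1(g_*)=\sigma^{-2}$ and
\begin{equation}\label{ab}
\beta(Rg)=\omega(g)\beta(g),\qquad \alpha(Rg)=\omega_1(g)\alpha(g)+\omega_2(g)\beta(g).
\end{equation}
\end{lem}

\begin{proof}
Near $0$ we have $g^p=\Phi\circ g$ with $\Phi$ univalent. If $\beta(g)=0$, the first and third derivatives of $\Phi\circ g$ vanish at $0$. Hence $A(0)=0$ and $\beta(Rg)=0$. If also $\alpha(g)=0$, then $\alpha(Rg)=0$. This gives (\ref{ab}).

For $g_*$ we have $\Phi'(1)=\sigma^{-3}$. Modulo functions of $x^4$,
$$
DR(g_*)w(x)=\sigma^{-1}\Phi'(g_*(\sigma x))\,w(\sigma x).
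$$
This operator is triangular in the monomials $x^k$, where $k\ne3$ and $4\nmid k$, with diagonal entries $\sigma^{k-4}$. Only $k=1,2$ are not contracting. Now apply (R2).
\end{proof}

Let $W^s$ and $W^u$ be the complex local stable and unstable manifolds. By (\ref{ab}), $W^s$ lies in $\{\alpha=\beta=0\}$. There it is given by one equation $u=0$ with $du\ne0$. We extend $u$ holomorphically to a neighborhood of $g_*$.

Each $g\in W^u$ has a backward orbit $g_{-k}\to g_*$. The function
$$
\hat\beta(g)=\lim_{k\to\infty}\sigma^{-3k}\beta(g_{-k})
$$
is holomorphic on $W^u$, and
\begin{equation}\label{Pi}
\beta(g)=\Pi(g)\hat\beta(g),\qquad \Pi(g)=\prod_{k\ge1}\sigma^3\omega(g_{-k})\neq0.
\end{equation}
The even maps form an invariant subspace containing two of the unstable directions. So the surface $\{\hat\beta=0\}$ consists exactly of the even maps in $W^u$.

Finally we recall the inclination lemma. Let a holomorphic operator $\RR$ have a hyperbolic fixed point with unstable manifold $W^u$ of dimension three. Let $\DD$ be a holomorphic $3$-disc meeting the local stable manifold transversally at a point $F^\sharp$. Then for large $n$ there is a holomorphic map $g\mapsto F(g)$, from any given compact part of $W^u$ into $\DD$, such that for $0\le k\le n$
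\begin{equation}\label{incl}
\|\RR^kF(g)-\RR^kF^\sharp\|\le C\theta^{n-k},\qquad \|\RR^kF(g)-g_{k-n}\|\le C\theta^{k}.
\end{equation}
The constants $C$ and $\theta<1$ are uniform for discs near $\DD$, and $F(g)$ depends holomorphically on parameters. The usual proof, by the contraction principle on orbit segments, does not use invertibility.

We write $Q_1\asymp Q_2$ if $|Q_1/Q_2|$ is bounded away from $0$ and $\infty$.

\section{Tricritical maps}\label{tri}

\begin{defn}
A real polynomial-like map $g$ is \emph{tricritical with lag $L$}, where $L$ is a power of two, if it has simple real critical points $c_1,c_2$ with the following properties.
\begin{enumerate}
\item $g^L(c_1)=c_2$.
\item On the interval with endpoints $g^L(c_2)$ and $c_2$, the map $g^L$ is a Feigenbaum map with turning point $c_1$.
\item The next $L-1$ images of this interval are disjoint from it and contain no critical points.
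\end{enumerate}
\end{defn}

For an example take $q(x)=x^3-3s^2x+s-2s^3$, which maps $c_1=-s$ to $c_2=s$. For $s^2=1/2$ these points form a cycle. As $s$ grows, $q$ stays unimodal on $[q(s),s]$ until $q^2(s)=q(s)$. By kneading theory \cite[Ch.~II]{dMvS}, some intermediate $s$ gives a Feigenbaum map. We fix such a tricritical cubic polynomial $g_c$. It has zero entropy on the real line, since it is increasing outside $[q(s),s]$.

If $g$ is tricritical, then $g^{2L}$ is a quartic Feigenbaum map near $c_1$. Let $m\ge4L$ be a large power of two. By (R1) the normalized return map
$$
\Psi h=A^{-1}\circ h^m\circ A\in\BB,\qquad A(0)\text{ near }c_1,
$$
is defined for $h$ near $g$, and $\Psi g\in W^s$ is as close to $g_*$ as we wish. Put
$$
E_1(h)=h^L(c_1(h))-c_2(h),\qquad E_2(h)=u(\Psi h).
$$
The real zeros of $(E_1,E_2)$ are the tricritical maps near $g$. Increasing $m$ changes these equations only by an invertible transformation. If $g$ has a third critical point $c_3$, we also consider one of the two functions
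$$
E_3(h)=h^L(c_3(h))-c_3(h)\qquad\text{or}\qquad E_3(h)=h(c_3(h))-h(c_1(h)).
$$
For $q_*$ we define $\Psi$ in the same way, near its critical point $0$.

\begin{prop}\label{trans}
\begin{enumerate}
\item At $g_c$, the functions $E_1,E_2$ are local coordinates on the plane of polynomials $x^3-ax+v$.
\item At a tricritical map $g\in W^u$ with $E_3(g)=0$, the functions $E_1,E_2,E_3$ are local coordinates on $W^u$.
\item At $q_*$, the operator $\Psi$ maps the family $-x^4+t_2x^2+t_1x+t_0$ transversally to $W^s$.
\end{enumerate}
\end{prop}

Two lemmas come first. In each of the three cases, $g$ denotes the base map and $E$ the system of equations. In the third case $E=(\alpha,\beta,u)\circ\Psi$.

\begin{lem}\label{subm}
The differential $dE$ is surjective on polynomial variations of $g$.
\end{lem}

\begin{proof}
The intervals $J_j=g^j(A(I))$, $0\le j<m$, are pairwise disjoint. Since $m$ may be increased, we may regard $E$ as a holomorphic function of the restriction of $h$ to an arbitrarily small neighborhood of these intervals and of the orbit of $c_3$. By Runge's theorem, we can then prescribe the variation independently near each $J_j$ and near $c_3$.

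A constant variation near $c_3$ changes $E_3$ and nothing else. A variation near $J_{m-1}$ does not change $E_1$ or $E_3$. Up to normalization it changes $G=\Psi g$ by $w\circ G$, with $w$ arbitrary. The unstable eigenvector in (R2) has the form $w\circ g_*$, and $G$ is close to $g_*$. So such a variation changes $u\circ\Psi$. Finally, a constant variation near $J_0$ changes $E_1$. In the third case the variations $x$ and $x^2$ near $J_0$ change $\beta\circ\Psi$ and $\alpha\circ\Psi$ independently.
\end{proof}

\begin{lem}\label{horiz}
Let $g:U\to V$ be a polynomial-like restriction with smooth boundaries, and let $dE(w)=0$. Let $X_0$ be a smooth vector field on $\overline V\setminus U$ with $w=X_0\circ g-g'X_0$ on $\partial U$. Then $X_0$ extends to a quasiconformal vector field $X$ on $V$ such that
\begin{equation}\label{coh}
w=X\circ g-g'X\ \text{ on }U,\qquad \|\bar\partial X\|_\infty\le\|\bar\partial X_0\|_\infty .
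\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{subm}, $w$ is tangent to a holomorphic disc $h_t$ in $\{E=0\}$. No critical orbit of $h_t$ escapes, and if $c_3$ is periodic it stays periodic.

Choose a holomorphic motion of $\overline V\setminus U$, with derivative $X_0$, which conjugates $g$ to $h_t$ on the boundary. Lift it by the dynamics to the complement of the filled Julia set. The interior of the filled Julia set is either empty or the basin of $c_3$. On that basin use the conformal motion given by the B\"ottcher coordinate and its lifts. By \cite{MSS} we obtain a holomorphic motion of $V$ by quasiconformal conjugacies.

Their Beltrami coefficients are $g$-invariant. Almost every orbit in the Julia set tends to the postcritical set \cite[Theorem 3.9]{McM1}. It therefore lands in the small Julia set of a quartic Feigenbaum renormalization, which is hybrid equivalent to $q_*$. By (P3), the coefficients vanish almost everywhere on the Julia set. Differentiate at $t=0$.
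\end{proof}

\begin{proof}[Proof of Proposition \ref{trans}]
We must show that a vector $w$ tangent to the family, with $dE(w)=0$, is zero.

In the polynomial cases, the variation of the B\"ottcher coordinate at infinity gives a holomorphic field $X_0=O(1/x)$. By Lemma \ref{horiz} it extends to an entire function. So $X=0$ and $w=0$.

Let $g\in W^u$, and let $w_{-k}\to0$ be the backward orbit of $w$. The map $g_{-k}$ is tricritical with lag $Lp^k$, and $w_{-k}$ lies in the kernel of its equations. The maps $g_{-k}$ have polynomial-like restrictions converging to one of $g_*$. So we can choose $X_0$ vanishing near $\partial V$, with $\|\bar\partial X_0\|_\infty\le C\|w_{-k}\|$. Apply Lemma \ref{horiz} and extend $X$ by zero. Iterating (\ref{coh}) and rescaling, we get
$$
w=X_k\circ g-g'X_k\ \text{ on }\Omega,
$$
where $X_k$ is a quasiconformal vector field on the plane and $\|\bar\partial X_k\|_\infty\to0$. Modulo affine fields, $X_k\to0$ locally uniformly. Hence $w=X\circ g-g'X$ with $X$ affine. The conditions $w(0)=w'''(0)=0$ force $X=0$.
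\end{proof}

\section{Return from the unstable manifold}\label{unst}

\begin{thm}\label{targets}
Arbitrarily near $g_*$ there are real tricritical maps $g_e,g_s\in W^u$ with the following properties.
\begin{enumerate}
\item Both have zero entropy on $I$ and no neutral cycles.
\item At both, $(E_1,E_2,\hat\beta)$ are local coordinates on $W^u$.
\item The map $g_e$ is even, so $\hat\beta(g_e)=0$.
\item The map $g_s$ has a sink, which attracts its third critical point, and $\hat\beta(g_s)\ne0$.
\end{enumerate}
\end{thm}

The delicate point is that $\hat\beta$ must vary along the tricritical curve through $g_s$. We obtain this by following a curve from $g_e$.

\begin{defn}
Let $g$ be a real quartic polynomial or a real map near $g_*$. Put $L=2^n$ and $T=g^L$. We say that $g$ has \emph{type $n$} if its three critical points are real and distinct, and for a suitable orientation of the line they are $c_1<c_2<c_3$ with the following properties.
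\begin{enumerate}
\item Let $J=[T(c_2),c_3]$. The intervals $g^j(J)$, $0\le j<L$, are pairwise disjoint and are ordered as a period doubling cycle. The map $T$ has maxima at $c_1$ and $c_3$.
\item $T(c_1)=c_2$, and $T$ is a Feigenbaum map on $[T(c_2),c_2]$.
\item $c_2\le T(c_3)\le c_3$.
\end{enumerate}
The map is \emph{symmetric} if $T(c_3)=c_2$.
\end{defn}

Such a map is tricritical, and $T(J)\subset J$. Near $g_*$, a map $g$ has type $n+N$ if and only if $Rg$ has type $n$.

A map of type $n$ has zero entropy. Indeed, $T$ is increasing on $[c_2,c_3]$, so an orbit in $J$ converges to a fixed point or enters $[T(c_2),c_2]$. Collapsing the intervals $g^j(J)$ leaves a unimodal map whose turning point lies in a period doubling cycle.

\begin{lem}\label{limits}
A limit of maps of type $n$ has type $n$. A limit of maps whose types tend to infinity is a quartic Feigenbaum map.
\end{lem}

\begin{proof}
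A periodic interval around $c_1$ cannot shrink to a point in the limit. It would give a superattracting cycle, and that cycle would attract $c_1$ for nearby maps.

Consider a limit of maps of type $n$. By this remark $c_1\ne c_2$, and $T$ is still a Feigenbaum map. If $c_2=c_3$, then (3) gives $T(c_2)\ge c_2$, which is impossible. The intervals $g^j(J)$ have disjoint interiors. Suppose two of them touch. Then $J$ touches some $J_k=g^k(J)$, $0<k<L$, at an endpoint fixed by $T$. This endpoint is not $T(c_2)$, whose orbit is infinite. Nor is it $c_3$: then $T$ would map both sides of this maximum to the side of $J$, whereas $T(J_k)\subset J_k$.

If the types tend to infinity, the limit has nested periodic intervals of all periods $2^j$, each containing all three critical points. Their intersection is a point, because there are no wandering intervals \cite[Ch.~IV]{dMvS}.
\end{proof}

Let $\KK_n$ be the set of maps of type $n$ in $W^u$. By Lemma \ref{limits} and (R1), $\KK_n$ is compact for large $n$, and it shrinks to $g_*$ as $n\to\infty$.

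\begin{lem}\label{unique}
For large $n$, the set $\KK_n$ contains exactly one symmetric map. This map is even.
\end{lem}

\begin{proof}
The symmetric type $n$ is realized by a piecewise monotone map: insert $T$ in the central interval of a period doubling cycle. By (P1) and (P2), it is realized by exactly one polynomial $q_n=-x^4+t_2x^2+t_1x+t_0$. This polynomial is even, since its outer critical values coincide. The critical orbits are bounded, so Lemma \ref{limits} gives $q_n\to q_*$. Hence $\Psi q_n$ is near $g_*$ for large $n$. Here we take $m$ to be a power of $p$.

Fix a small neighborhood $\UU$ of $g_*$. By Lemma \ref{limits} and compactness of $R$, a map of sufficiently large type in $\UU\cap R(\UU)$ is so close to $W^s$ that its renormalization lies in $\UU$ again. Thus, for $n$ large and fixed, the renormalizations of $\Psi q_{n+kN}$ stay in $\UU$ until they reach type $n$. As $k\to\infty$, these last renormalizations accumulate at a map with an infinite backward orbit in $\overline\UU$. That map lies in $W^u$. It is even, symmetric and of type $n$.

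Conversely, a symmetric map in $\KK_n$ is a non-degenerate zero of $(E_1,E_2,E_3)$, by Proposition \ref{trans}(2). By Proposition \ref{trans}(3) and the inclination lemma, it is the limit of renormalizations of real symmetric polynomials of type $n+kN$, $k\to\infty$. These are the $q_{n+kN}$, so the map is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{targets}]
Let $g_e$ be the symmetric map in $\KK_n$. The function $E_3(h)=h(c_3)-h(c_1)$ vanishes on the even surface $\{\hat\beta=0\}$. So by Proposition \ref{trans}(2), $(E_1,E_2,\hat\beta)$ are coordinates at $g_e$. Near $g_e$, the set $\KK_n$ is one half of the smooth curve $\{E_1=E_2=0\}$.

Near any of its points, $\KK_n$ consists of the real zeros of $(E_1,E_2)$ that satisfy the inequalities (3). Consider the one-dimensional irreducible components of the complex zero set on which $\hat\beta$ is not constant. Let $\Gamma$ be the set of points of $\KK_n$ lying on such components. Since $\KK_n$ is compact, $\Gamma$ is a finite graph.

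The real locus of an irreducible germ of a curve is a point or a pair of half-branches. Hence a vertex of $\Gamma$ has even valence if both inequalities in (3) are strict there. The vertex $g_e$ has valence one. So there is another vertex of odd valence. By Lemma \ref{unique} it is not symmetric, and therefore it satisfies $T(c_3)=c_3$.

By Proposition \ref{trans}(2), near this vertex $dE_1\wedge dE_2\neq0$ and the zero set is a smooth curve. The function $\hat\beta$ is not constant on it. Choose $g_s\in\KK_n$ on this curve, near the vertex, so that $\hat\beta$ and its derivative along the curve are non-zero. The superattracting cycle of $c_3$ persists as a sink.

Finally, a real neutral cycle of $g_e$ or $g_s$ would attract a critical point. All critical orbits are accounted for, so there is none.
\end{proof}

\section{Thin maps}\label{thin}

A \emph{thin map} is a bounded holomorphic map $F=(F_1,F_2)$ on $\Omega\times\mathbb D$ which is close to $(g(x),0)$ for some one-dimensional map $g$. Here $\mathbb D$ is the unit disc. If $g=g_c$, we replace $\Omega$ by a large disc. Put
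$$
G_F(x)=F_1(x,0),\qquad \eps(F)=\sup\|F(x,y)-F(x,0)\|.
$$
The map is \emph{normalized} if $G_F\in\BB$ and $F_2(0,0)=0$. We write $\alpha(F)$ and $\beta(F)$ for $\alpha(G_F)$ and $\beta(G_F)$.

We say that $F$ has \emph{Jacobian $\rho$ up to distortion $H$} if there is a holomorphic function $h$ on its domain with
$$
F^*(h\,dx\wedge dy)=\rho\,h\,dx\wedge dy,\qquad H^{-1}\le|h|\le H.
$$
Then $|\Jac F^k|$ and $|\rho|^k$ agree up to a factor $H^2$ along orbit segments in the domain.

Let $z_j=(x_j,y_j)$ denote an orbit. Suppose that between times $i$ and $j$ it follows a fixed univalent branch of $g^{j-i}$. Then $x_i\mapsto x_j$ is univalent for each $y_i$, with $\partial x_j/\partial x_i\asymp1$. So the segment is determined by $(x_j,y_i)$, and in these variables
\begin{equation}\label{cross}
\frac{\partial y_j}{\partial y_i}=\frac{\Jac F^{j-i}(z_i)}{\partial x_j/\partial x_i}.
\end{equation}

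Let $F$ be near $F_*=(g_*,0)$ and let $x_0$ be near $\sigma\Omega$. The steps from time $1$ to time $p$ are univalent, and so are those from $1-p$ to $0$. Define $\RR F$ to be the map
$$
(x_0,y_{1-p})\mapsto(x_p,y_1),
$$
rescaled by $(x,y)\mapsto(Ax,\,y_*+y/2)$. The affine map $A$ and the small number $y_*$ are chosen so that $\RR F$ is normalized. The embedding $\chi$ which sends $(x,y)$ to $z_{1-p}$ conjugates $\RR F$ to $F^p$, and $\Jac\chi\asymp1$.

\begin{lem}\label{R2d}
The map $F_*$ is a hyperbolic fixed point of the holomorphic operator $\RR$ on normalized thin maps. Its unstable manifold is $W^u\times\{0\}$. Moreover,
$$
G_{\RR F}=RG_F+O(\eps(F)),\qquad \eps(\RR F)\le C\eps(F)^2 .
$$
If $F$ has Jacobian $\rho$ up to distortion $H$, then $\RR F$ has Jacobian $\rho^p$ up to distortion $CH$, and
\begin{equation}\label{sharp}
\eps(\RR F)\le CH^2|\rho|^{p-1}\eps(F).
\end{equation}
\end{lem}

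\begin{proof}
We have $\RR(g,0)=(Rg,0)$ and
$$
D\RR(F_*)(w_1,w_2)=\big(DR(g_*)\,w_1(\cdot,0),\ 2w_2(\sigma x,0)\big).
$$
Since $w_2(0,0)=0$ and $2|\sigma|<1$, the second component is contracted. So hyperbolicity follows from Lemma \ref{hyp}.

The $x$-coordinates of an orbit form an $O(\eps(F))$-pseudo-orbit of $G_F$. This gives the first estimate. The variable $y_{1-p}$ enters only through $y_0$, and $y_0$ affects $z_1$ with a derivative $O(\eps(F))$. Now (\ref{cross}) gives both bounds on $\eps(\RR F)$, because $\Jac F=O(\eps(F))$. The new area form is the pullback of the old one by $\chi$.
\end{proof}

Next let $F$ be near $(g,0)$, where $g$ is tricritical with lag $L$. An orbit starting near $c_1$ passes a fold at times $0$ and $L$. Its other steps up to time $m$ are univalent. So there are two transitions
$$
F^-:(x_0,y_{L+1-m})\mapsto(x_L,y_1),\qquad F^+:(x_L,y_1)\mapsto(x_m,y_{L+1}).
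$$
Let $\Psi F$ be $F^+\circ F^-$, normalized as above. Then $\Psi(h,0)=(\Psi h,0)$. Again $\Psi F$ is conjugate to $F^m$ by an embedding $\chi$ with $\Jac\chi\asymp1$.

The next lemma shows that the Jacobian excites the direction $\beta$.

\begin{lem}\label{coupling}
Let $F$ be near $(g,0)$. Suppose it has Jacobian $\rho\ne0$ up to distortion $H\ge2$, and $\eps(F)\le H|\rho|$. Then there is a number $K(F)\ne0$, depending holomorphically on $F$ and real for real $F$, such that
\begin{gather}
H^{-C}|\rho|^L\le|K(F)|\le H^C|\rho|^L,\qquad \eps(\Psi F)\le H^C|\rho|^{m-L},\label{Kbd}\\
\beta(\Psi F)=K(F)+O\big(|\alpha(\Psi F)|^2+H^C|\rho|^{2L}\big).\label{Kmain}
\end{gather}
\end{lem}

\begin{proof}
In this proof $\lesssim$ and $\approx$ hide factors $H^{C}$. By (\ref{cross}),
$$
|\partial_yF^-|\lesssim|\rho|^{m-L}\approx|\Jac F^-|,\qquad |\partial_yF^+|\lesssim|\rho|^{L}\approx|\Jac F^+|.
$$
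This gives the bound on $\eps(\Psi F)$.

Write $F^-(x,y_*)=(\xi(x),\gamma(x))$, and let $x^-$ be the critical point of $\xi$ near $c_1$. Put $\phi(x)=F^+_1(x,\gamma(x^-))$, and let $x^+$ be its critical point near $c_2$. Define
$$
K=\gamma'(x^-)\cdot\partial_yF_1^+(x^+,\gamma(x^-)).
$$
At these two critical points,
$$
\Jac F^-=-\gamma'\,\partial_yF_1^-,\qquad \Jac F^+=-\partial_yF_1^+\,\partial_xF_2^+ .
$$
The derivatives $\gamma'$ and $\partial_xF_2^+$ are bounded. Hence $|\gamma'(x^-)|\approx1$ and $|\partial_yF_1^+|\approx|\rho|^L$. This proves (\ref{Kbd}).

Before rescaling, $G_{\Psi F}$ equals $\phi\circ\xi+\Delta$, where
$$
\Delta(x)=F_1^+(\xi(x),\gamma(x))-F_1^+(\xi(x),\gamma(x^-)).
$$
Put $e=\xi(x^-)-x^+$, and $d=|e|+H^C|\rho|^L$. The function $\Delta$ and its derivatives are $\lesssim|\rho|^L$, and $\Delta'(x^-)=K+O(d^2)$. At $x^-$ the first four derivatives of $\phi\circ\xi$ are, in order,
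$$
0,\qquad \asymp e,\qquad O(e),\qquad \asymp1 .
$$
So the point $A(0)$, where the third derivative of $\phi\circ\xi+\Delta$ vanishes, is within $O(d)$ of $x^-$. The first derivative there is $K+O(d^2)$. The second derivative shows that $d=O(|\alpha(\Psi F)|+H^C|\rho|^L)$. This proves (\ref{Kmain}).
\end{proof}

\begin{rem}\label{oned}
For $F=(h,0)$ we have $\Delta=0$ and $e=E_1(h)$. The same computation gives $\beta(\Psi h)=O(E_1^2)$ and $\alpha(\Psi h)\asymp E_1$.
\end{rem}

\section{Splitting of the critical point}\label{split}

We use three \emph{models}. Each is a holomorphic family $g_\zeta$, parametrized by $\zeta=(E_1,E_2)$ in a small bidisc $D$ around $0$.
\begin{itemize}
\item The \emph{cubic model} is the family $x^3-ax+v$ near $g_c$.
\item The \emph{even model} is the surface $\{\hat\beta=0\}\subset W^u$ near $g_e$.
\item The \emph{sink model} is the surface $\{\hat\beta=\hat\beta(g_s)\}\subset W^u$ near $g_s$.
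\end{itemize}
They exist by Proposition \ref{trans} and Theorem \ref{targets}. Each has its own lag $L$ and period $m$. The constants are chosen in this order: a small neighborhood of $F_*$ well containing $W^u$, then the models and their periods, then $D$, then a small $\delta>0$.

\begin{defn}
An \emph{$M$-family} over a model is a holomorphic family of thin maps $F_{\zeta,\ell}$, defined for $\zeta\in D$ and $|\ell-\ell_0|<M$. Its \emph{center} $\ell_0$ is real, with $\ell_0\le-2M$. The family is real for real parameters, and satisfies the following.
\begin{enumerate}
\item $\|F_{\zeta,\ell}-(g_\zeta,0)\|\le\delta$.
\item $F_{\zeta,\ell}$ has Jacobian $\rho=\pm e^\ell$ up to distortion $e^{\sqrt M}$.
\item $\eps(F_{\zeta,\ell})\le e^{\sqrt M}|\rho|$.
\end{enumerate}
\end{defn}

\begin{thm}\label{repro}
There are $r,\kappa,M_0>0$ with the following property. Let $F_{\zeta,\ell}$ be an $M$-family over one of the models, with $M\ge M_0$. Let $\ell_1$ be real, with $|\ell_1-\ell_0|<M/4$. Then there are an integer $n$ and a holomorphic map
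$$
Z:D\times\{|\ell-\ell_1|<r\}\to\tfrac12D,
$$
real for real arguments, such that
$$
F'_{\zeta',\ell'}=\RR^n\Psi F_{Z(\zeta',\ell),\ell},\qquad \ell'=mp^n\ell,
$$
is an $M'$-family over the even model. Its center is $mp^n\ell_1$, and $M'=rmp^n\ge2M$.

For $\ell_1$ in an open set of measure at least $\kappa M$, the same holds with the sink model in place of the even one.
\end{thm}

\begin{proof}
Below, $|\ell-\ell_0|<M/2$, and $o(1)$ refers to $M\to\infty$, uniformly in all other data. Note that $|\rho|\le e^{-M}$.

\smallskip\noindent\emph{Step 1. An auxiliary parameter.}
For fixed $\ell$ consider the $3$-disc
$$
(\zeta,\tau)\mapsto\Psi F_{\zeta,\ell}+(\tau x,0).
$$
Suppose first that $F_{\zeta,\ell}$ is replaced by $(g_\zeta,0)$. By Remark \ref{oned}, at the origin $d\beta=d\tau$, the form $d\alpha$ is a non-zero multiple of $d\zeta_1$, and $du=d\zeta_2$ modulo $d\tau$. So this disc is transverse to the stable manifold.

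For small $\delta$, the Cauchy estimates give the same conclusion for $F_{\zeta,\ell}$, uniformly. Let $F^\sharp(\ell)$ be the point of intersection and $\zeta^\sharp(\ell)=O(\delta)$ its parameter. Both are holomorphic and bounded for $|\ell-\ell_0|<M$. Their derivatives in $\ell$ are therefore $O(1/M)$.

For $g$ in a compact part of $W^u$, the inclination lemma gives a point $F^0$ of the disc satisfying (\ref{incl}). Its parameters $\zeta$ and $\tau$ are holomorphic functions of $(g,\ell)$, and $\zeta=\zeta^\sharp(\ell)+O(\theta^n)$. We want to solve $\tau=0$.

\smallskip\noindent\emph{Step 2. The passage near $F_*$.}
Let $\alpha_k,\beta_k,\eps_k,G_k$ refer to $\RR^kF^0$. By Lemma \ref{R2d}, $\eps_k\le C^{-1}(C\eps_0)^{2^k}$. Together with (\ref{ab}), the same lemma gives
$$
\beta_{k+1}=\omega(G_k)\beta_k+O(\eps_k),\qquad \alpha_{k+1}=\omega_1(G_k)\alpha_k+O(|\beta_k|+\eps_k).
$$
Use the first estimate in (\ref{incl}) for $k\le n/2$ and the second for $k>n/2$. As $n\to\infty$ we get
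$$
\sigma^{3n}\prod_{k<n}\omega(G_k)-S(\ell)\Pi(g)\to0,\qquad S(\ell)=\prod_{k\ge0}\sigma^3\omega\big(G_{\RR^kF^\sharp(\ell)}\big).
$$
Here $S\asymp1$ and $S'=O(1/M)$. Also $\beta_n=\beta(g)+O(\theta^n)$.

In Step 3 we will have $n\to\infty$ as $M\to\infty$. Solving the two recursions backwards and using (\ref{Pi}), we obtain
\begin{equation}\label{entry}
\beta_0=\sigma^{3n}S(\ell)^{-1}\big(\hat\beta(g)+o(1)\big)+O(\eps_0),\qquad \alpha_0=O(\sigma^{2n}+\eps_0).
\end{equation}

\smallskip\noindent\emph{Step 3. The equation $\tau=0$.}
By (\ref{Kbd}), the holomorphic function $\log K(F_{\zeta,\ell})-L\ell$ has real part $O(\sqrt M)$. So on the half-size domain its derivatives are $O(\sqrt M)$ in $\zeta$ and $O(M^{-1/2})$ in $\ell$. Put
$$
B(\ell)=S(\ell)K(F_{\zeta^\sharp(\ell),\ell}),\qquad B_n(\ell)=\sigma^{-3n}B(\ell).
$$
Then $B$ is real for real $\ell$, and
\begin{equation}\label{slope}
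B'/B=L+o(1).
\end{equation}

Suppose that $B_n(\ell)\asymp1$. Then $|\sigma|^{3n}=|\rho|^Le^{O(\sqrt M)}$, and so $n\asymp\log|\rho|$. In particular $n\ge M/C$. It follows that the values of $K$ at $\zeta$ and at $\zeta^\sharp(\ell)$ agree up to a factor $1+o(1)$.

Since $m\ge4L$, (\ref{Kbd}) gives $\eps_0=o(|\sigma|^{3n})$. By (\ref{entry}), the error term in (\ref{Kmain}) is $o(|\sigma|^{3n})$ as well. Now $\tau=\beta_0-\beta(\Psi F_{\zeta,\ell})$. Therefore
\begin{equation}\label{tau}
\sigma^{-3n}S(\ell)\,\tau=\hat\beta(g)-B_n(\ell)+o(1).
\end{equation}

\smallskip\noindent\emph{Step 4. Choice of $n$.}
Let $\beta_*$ be the value of $\hat\beta$ on the target model. Near the target, use the coordinates $g=(\zeta',\hat\beta)$. Choose a small $\delta'>0$ such that $g$ is $\delta/2$-close to $g_{\zeta'}$ whenever $|\hat\beta-\beta_*|\le\delta'$. For the sink model we also take $\delta'<|\beta_*|$. Suppose that
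\begin{equation}\label{phase}
|B_n(\ell_1)-\beta_*|<\delta'/4,\qquad B_n(\ell_1)\asymp1 .
\end{equation}
By (\ref{slope}) there is a constant $r$ such that $|B_n(\ell)-\beta_*|<\delta'/2$ for $|\ell-\ell_1|<r$. By (\ref{tau}) and Rouch\'e's theorem, the equation $\tau=0$ has a unique solution $\hat\beta$ in the disc $|\hat\beta-\beta_*|<\delta'$. The solution is holomorphic in $(\zeta',\ell)$. By uniqueness it is real for real arguments. Let $Z(\zeta',\ell)$ be the corresponding value of $\zeta$. It is $O(\delta)$, so it lies in $\frac12D$.

For the even model $\beta_*=0$. The largest $n$ with $|B_n(\ell_1)|<\delta'/4$ satisfies (\ref{phase}), whatever $\ell_1$ is.

For the sink model recall that $\sigma^3<0$. So $B_n$ takes both signs as $n$ varies. By (\ref{slope}), every interval of $\ell_1$ of length $6\,|\log|\sigma||+1$ contains a subinterval of definite length on which (\ref{phase}) holds for some $n$. This gives $\kappa$.

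\smallskip\noindent\emph{Step 5. The new family.}
It is within $\delta/2+O(\theta^n)$ of the target model. It has Jacobian $\rho^{mp^n}=e^{\ell'}$ up to distortion $C^{n+1}e^{\sqrt M}$. Since $\tau=0$, we may apply (\ref{sharp}) at each step. As $\log|\rho|=O(n)$ and $M=O(n)$, this gives
$$
\eps_n\le e^{O(n^2)}|\rho|^{m(p^n-1)}=e^{O(n^2)}|e^{\ell'}|.
$$
Finally $M'=rmp^n$ is exponentially large in $n$. So $n^2=o(\sqrt{M'})$ and $M'\ge2M$. Also $mp^n\ell_1\le-2M'$. All the conditions for an $M'$-family hold.
\end{proof}

\section{Infinitely many sinks}\label{sinks}

\begin{thm}\label{main}
There are $b_0>0$ and a residual subset $\mathcal G\subset(-b_0,b_0)$ of full Lebesgue measure with the following property. For every $b\in\mathcal G$ there are $a,v\in\mathbb R$ such that the H\'enon map
$$
F_{a,v,b}(x,y)=(x^3-ax+v-by,\,x)
$$
has zero topological entropy and infinitely many sinks. Every periodic orbit of this map is hyperbolic, and its period is a power of two.
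\end{thm}

We first check that a renormalization step discards only periodic recurrence. Let $Q=I\times[-\frac12,\frac12]$. For a map near $(g_c,0)$ we use, in place of $I$, an interval so large that $Q$ contains all bounded orbits of the rescaled H\'enon maps below.

\begin{lem}\label{filt}
Let $g$ be one of $g_*,g_c,g_e,g_s$, and put $m=p$ if $g=g_*$. Let $F$ be a real thin diffeomorphism sufficiently close to $(g,0)$. Let $Q'$ be the image under $\chi$ of the rectangle of its renormalization. Then every ergodic measure of $F$ in $Q$ is of one of two kinds.
\begin{enumerate}
\item It lives on one of finitely many hyperbolic periodic orbits, whose periods are powers of two.
\item It lives on the orbit of $Q'$.
\end{enumerate}
The period of a periodic point in $Q'$ is divisible by $m$.
\end{lem}

\begin{proof}
Let $O=A(\inter I)$, where $A$ is the rescaling for $g$. Then $g^m(\overline O)\subset O$, and the first $m$ images of $\overline O$ are disjoint. An $F$-orbit whose $x$-coordinate enters $O$ follows these intervals cyclically and enters $Q'$. The orbit of $Q'$ in turn passes over $O$. This gives the last statement, and it gives (2) for measures that charge $O\times[-\frac12,\frac12]$.

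Let $\Lambda$ be the compact set of points whose $g$-orbit stays in the base of $Q$ and avoids $O$. Remove from $\Lambda$ the basin of the sink, if $g=g_s$. The remaining set contains no critical points and no non-repelling cycles. By Ma\~n\'e's theorem \cite[\S III.5]{dMvS} it is expanding. By shadowing, a chain class in it that is not a periodic orbit would produce positive entropy. Since $g$ has zero entropy, the chain recurrent set of $g|\Lambda$ consists of finitely many hyperbolic cycles. Their periods are powers of two.

A recurrent $F$-orbit that avoids $O$ projects to periodic pseudo-orbits of $g$. As $F\to(g,0)$, these accumulate only on the chain recurrent set of $g|\Lambda$. So the orbit stays near one of the hyperbolic cycles, and it is the continuation of that cycle.
\end{proof}

We choose the neighborhood of $F_*$, the bidisc $D$ and $\delta$ so small that Lemma \ref{filt} applies to all the real maps in \S\ref{split}. We also require that the sink of $g_s$ persist for all real maps in a family over the sink model.

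\begin{proof}[Proof of Theorem \ref{main}]
After rescaling $y$, the H\'enon map becomes
$$
(x,y)\mapsto(x^3-ax+v-C_0by,\ x/C_0).
$$
Take $C_0$ large and then $M_0$ large. With $b=\pm e^\ell$, these maps form an $M_0$-family over the cubic model around any center $\ell_0\le-2M_0$.

A \emph{descendant} of a family is a family obtained from it by one or more applications of Theorem \ref{repro}. In every descendant $\ell=t\log|b|$ for some integer $t$. The \emph{core} of a family is the interval of real $b$, of the given sign, for which $|\ell-\ell_0|<M/4$. Countably many initial cores cover a punctured interval $0<|b|<b_0$.

Fix a family. Let $\mathcal A$ be the set of $b$ in its core which also lie in the core of a descendant over the sink model. This set is open. Take any $b$ in the core and apply Theorem \ref{repro} repeatedly, with the even model, centered at $b$. We get descendants whose cores shrink to $b$. By the second part of that theorem, $\mathcal A$ fills a definite proportion of each of these cores. So $\mathcal A$ is dense, and its complement in the core has no Lebesgue density points. Hence that complement is nowhere dense and has measure zero.

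Choose countably many descendants over the sink model whose cores cover $\mathcal A$. Repeat the argument for each of them, and so on. Let $\mathcal G$ be what remains after removing all the exceptional sets. It is residual and has full measure. Each $b\in\mathcal G$ lies in the cores of an infinite chain of descendants, infinitely many of which are over the sink model.

Fix such a $b$. Each map $Z$ of the chain sends the real part of $D$ into a compact subset of it. So there is a real parameter $(a,v)$ which belongs to every family of the chain. Put $f=F_{a,v,b}$.

Counting each application of $\Psi$ and of $\RR$ as one step, we obtain real renormalizations $F_k$ of $f$. Each $F_k$ is conjugate on its rectangle to $f^{t_k}$, where the $t_k\to\infty$ are powers of two. Lemma \ref{filt} applies to every $F_k$. Thus an ergodic measure $\mu$ of $f$ either lives on a hyperbolic periodic orbit of period a power of two, or lives on the orbits of all the rectangles.

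In the second case $\mu$ is not periodic, since its period would be divisible by every $t_k$. Moreover $t_kh_\mu(f)$ is at most the entropy of $F_k$ on its rectangle. This entropy is bounded, because the derivatives of the $F_k$ are. Hence $h_\mu(f)=0$. By the variational principle $f$ has zero entropy.

Whenever $F_k$ belongs to a family over the sink model, it has a sink. This gives a sink of $f$ whose period is divisible by $t_k$. So $f$ has infinitely many sinks.
\end{proof}

\begin{cor}\label{open}
Let $b\in\mathcal G$ and $j\ge1$. There is an open set of cubic H\'enon maps, containing a map with Jacobian $b$, in which every map has zero entropy, finitely many periodic orbits and at least $j$ sinks.
\end{cor}

\begin{proof}
Stop the chain at a family with very large $M$, after at least $j$ sinks have appeared. By (R2) there is a real map $g\in W^u$, a function of $x^4$, whose critical point is periodic with period a power of two. It has zero entropy and $\hat\beta(g)=0$. The proof of Lemma \ref{filt} applies to $g$ with $O=\emptyset$. So the only ergodic measures of a thin map near $(g,0)$ live on finitely many hyperbolic cycles.

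Step 4 in the proof of Theorem \ref{repro}, with target $g$, gives a real parameter whose last renormalization is as close to $(g,0)$ as required. Only finitely many renormalizations are involved. Hence all the conditions persist under small changes of $(a,v,b)$.
\end{proof}

\begin{rem}
The renormalizations $F_k$ in the proof of Theorem \ref{main} do not converge. They accumulate at the quartic fixed point, and they return infinitely often near $g_s$, which has three distinct critical points. For quadratic H\'enon maps with zero entropy, convergence of renormalizations is asked about in \cite[\S3.2]{H}.
\end{rem}

\section*{Appendix: Open Problems}

\noindent\underline{Problem I:} Does the conclusion of Theorem \ref{main} hold for every small $b\ne0$?

\medskip
\noindent\underline{Problem II:} Can a real analytic dissipative map with zero entropy have infinitely many Cantor attractors? In our construction each additional one would use up a parameter.

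\medskip
\noindent\underline{Problem III:} Is there a quadratic H\'enon map with zero entropy and infinitely many sinks? Its Jacobian cannot be small.

\section*{Nomenclature}
\begin{itemize}
\item[$\alpha,\beta$] second and first derivatives at $0$, \S\ref{prelim}
\item[$\hat\beta$] linearization of $\beta$ on $W^u$, \S\ref{prelim}
\item[$E_1,E_2$] equations of the tricritical locus, \S\ref{tri}
\item[$\eps(F)$] dependence of a thin map on $y$, \S\ref{thin}
\item[$g_*$] quartic fixed point, \S\ref{prelim}
\item[$g_c$] tricritical cubic polynomial, \S\ref{tri}
\item[$g_e,g_s$] tricritical maps in $W^u$, \S\ref{unst}
\item[$K(F)$] coupling of the two folds, \S\ref{thin}
\item[$L,m$] lag and return time, \S\ref{tri}
\item[$p,\sigma$] period and scaling factor of $R$, \S\ref{prelim}
\item[$R,\RR$] renormalization in dimensions one and two, \S\S\ref{prelim}, \ref{thin}
\item[$\Psi$] renormalization of a tricritical map, \S\S\ref{tri}, \ref{thin}
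\end{itemize}

\end{document}
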